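\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\swapnumbers
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Embedding Riemann surfaces with irregular boundaries]
{Embedding Riemann surfaces with irregular boundaries into $\C^2$ with interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We embed properly into $\C^2$, with interpolation on discrete sequences, every domain in the sphere or a torus whose nondegenerate boundary components are dense in the boundary, apart from finitely many punctures. The number and shape of the components are arbitrary. Without punctures, the same holds for relatively compact domains of any genus in complex curves in $\C^2$. We also show that every open Riemann surface embeds properly into $\C^2$ after a suitable discrete set is deleted.
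\end{abstract}
\maketitle

\section{Introduction}

By work of Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Sch}, a Stein manifold of dimension $n\ge2$ can be realized as a closed submanifold of $\C^{[3n/2]+1}$. The values of the embedding can be prescribed on a discrete sequence \cite{FIKP}. For $n=1$ the formula predicts that every open Riemann surface embeds properly into $\C^2$. This is the Forster--Bell--Narasimhan conjecture, which is open.

Following Kutzschebauch, L\o w and Wold \cite{KLW}, a Riemann surface $X$ is said to \emph{embed with interpolation} if, whenever $\{a_j\}\subset X$ and $\{b_j\}\subset\C^2$ are closed discrete sequences of distinct points, some proper holomorphic embedding $X\to\C^2$ sends each $a_j$ to $b_j$. They established this property for the surfaces then known to embed, among them the finitely connected planar domains. Forstneri\v c and Wold \cite{FW09} added the interior of every compact bordered complex curve in $\C^2$.

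For infinitely many boundary components the main result is also due to Forstneri\v c and Wold \cite{FW13}: a circle domain embeds properly if all but finitely many of its point components are limits of its complementary discs. By He and Schramm \cite{HS}, this covers the planar domains with countably many boundary components, only finitely many of which are isolated points. The proof depends on the discs being round. Tori, higher genus and uncountably many components are raised as problems in \cite{FW13}; see also Alarc\'on and Forstneri\v c \cite{AF}. Majcen \cite{Maj} treated some infinitely connected domains in bordered curves, with a restriction on the accumulation of the boundary. Certain infinite sets of punctures are allowed in \cite{KP}, and specially constructed Cantor sets in \cite{Or,DW,AF}.

Let $X$ be an open Riemann surface of finite genus. An end of $X$ is a \emph{puncture} if it is conformally the centre of a punctured disc. Adapting Sario's terminology (see \cite{Oik}), we call an end \emph{weak} if its cluster set is a single point under every conformal embedding of $X$ in a compact Riemann surface. Consider the condition
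\begin{itemize}
\item[$(*)$] $X$ has finite genus and finitely many punctures, and every neighbourhood of any other end contains an end that is not weak.
\end{itemize}

\begin{theorem}\label{Main}
An open Riemann surface $X$ satisfying $(*)$ embeds with interpolation in each of the following cases:
\begin{itemize}
\item[(1)] $X$ has genus zero.
\item[(2)] $X$ has genus one.
\item[(3)] $X$ has no punctures and is a relatively compact domain in a Riemann surface that admits an injective holomorphic immersion into $\C^2$.
\end{itemize}
In every genus, $(*)$ implies that $X\setminus S$ embeds with interpolation for some finite set $S\subset X$.
\end{theorem}

A domain in a compact surface satisfies $(*)$ if it has finitely many isolated boundary points and its nondegenerate boundary components are dense in the rest of the boundary. By Baire's theorem this holds if at most countably many boundary components are points and only finitely many of these are isolated. In particular, \emph{every domain in the sphere or a torus, and every relatively compact domain in a smooth complex curve in $\C^2$, embeds with interpolation if none of its boundary components is a point.} Theorem \ref{Main} contains the results of \cite{FW09,FW13} quoted above, and all cases of \cite[Theorem 1]{KLW} except the one with infinitely many punctures.

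A proof of Koebe's circle domain conjecture has been announced \cite{OAI}. Combined with \cite{FW13}, it gives a proper embedding of a planar domain when the discs of a circle model are dense in the boundary. However, a conformal map can collapse a nondegenerate boundary component to a point, while $(*)$ may be verified in any realization. We make no use of uniformization by circles.

Our second theorem has no hypothesis on the surface.

\begin{theorem}\label{All}
Let $X$ be an open Riemann surface and $\{a_j\}\subset X$ a closed discrete sequence of distinct points. There is a closed discrete set $P\subset X\setminus\{a_j\}$ such that, for every closed discrete sequence $\{b_j\}\subset\C^2$ of distinct points, some proper holomorphic embedding $X\setminus P\to\C^2$ sends each $a_j$ to $b_j$.
\end{theorem}

This may be compared with the theorem of Alarc\'on and L\'opez \cite{AL} that $X$ contains a subdomain, homeomorphic to $X$, which embeds properly.

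We do not prove the conjecture itself. The set $P$ cannot be prescribed or removed by our method. Theorem \ref{Main} does not cover infinitely many punctures or Cantor sets of weak ends, and in genus at least two it needs an initial embedding.

The proof of Theorem \ref{Main} builds on Wold's way of pushing a boundary to infinity by an automorphism and a shear \cite{W}. We also use the exposing of boundary points and the clustering of components into discs from \cite{FW09,FW13}, and the idea of \cite{AF} of bringing points back from infinity after each step. The new point is to push in two rounds. The first round moves finitely many boundary circles and ignores whatever accumulates on them. The second round fixes collars of these circles and moves everything else. It needs a passage to infinity, which is either a free boundary arc or a temporary pole at a point component. A circular slit map shows that one of the two is always available.

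\section{Proof of Theorem \ref{Main}}

We write $\Delta_\rho\subset\C$ and $B_r\subset\C^2$ for open discs and balls about the origin. An \emph{embedding} is an injective holomorphic immersion, not necessarily proper. A \emph{meromorphic embedding} is a meromorphic map to $\C^2$ that is an embedding off its poles.

The letter $M$ denotes a compact connected bordered Riemann surface, lying with analytic boundary in an open surface $W$. The components of $bM$ are called \emph{circles}. An \emph{inward shift} is a smooth injective map of a neighbourhood of $M$ into the interior of $M$ that is $\mathcal C^1$-close to the identity, equal to it off collars of the circles, and holomorphic near $bM$. In a collar $\{0\le\Re u<\ell\}/2\pi i\mathbb Z$ one can take $u+\tau\beta(\Re u)$, with $\tau>0$ small and $\beta$ a cutoff function.

A compact set in a surface is \emph{cellular} if it has a basis of neighbourhoods that are discs. We use two standard topological facts.
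\begin{itemize}
\item[(T1)] A component of a compact set $F$ has arbitrarily small connected, smoothly bounded neighbourhoods whose boundaries miss $F$. They can be taken to be discs if the component is cellular, and collars if it is a circle of $M\supset F$.
\item[(T2)] If every component of a compact set $F$ in an open surface $O$ lies in an open disc in $O$, then finitely many disjoint closed discs in $O$ cover $F$.
\end{itemize}
For (T2), cover $F$ by disjoint connected, smoothly bounded sets, each contained in a disc, fill them in, and keep the maximal ones.

We also quote the following results, where $\Lambda\subset\C^2$ is compact and polynomially convex.
\begin{itemize}
\item[(A1)] If $\theta_t$, $0\le t\le1$, is a smooth isotopy of injective holomorphic maps near $\Lambda$, with $\theta_0=\mathrm{id}$ and every $\theta_t(\Lambda)$ polynomially convex, then $\theta_1$ is a uniform limit on $\Lambda$ of automorphisms of $\C^2$ \cite[Theorem 4.12.1]{Fbook}.
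\item[(A2)] Finitely many points outside $\Lambda$ can be sent to any distinct points outside $\Lambda$ by an automorphism arbitrarily close to the identity on $\Lambda$ \cite[Proposition 2.1]{F99}.
\item[(A3)] If $V\subset\C^2$ is a closed analytic curve and $Z\subset V$ is a compact $\cO(V)$-convex set containing $\Lambda\cap V$, then $\Lambda\cup Z$ is polynomially convex \cite[Lemma 6.5]{F99}.
\item[(A4)] Let $V\subset\C^2$ be a closed analytic curve and $\{a_j\}\subset V$ a tame sequence. For every closed discrete sequence $\{b_j\}$ of distinct points there is a biholomorphism of a domain containing $V$ onto $\C^2$ that sends each $a_j$ to $b_j$ \cite[Theorem 1.3]{FIKP}. A closed discrete sequence is tame if a coordinate function tends to infinity along it, or if it lies on an algebraic curve \cite{RR}.
\end{itemize}

\begin{lemma}\label{correct}
Let $W_0\Subset W$ be open, $S\subset W_0$ finite and $\e>0$. There is $\delta>0$ such that the following holds. If $\chi$ is a smooth injective map of a Riemann surface into $W_0$ with $|\bar\partial\chi|<\delta|\partial\chi|$, then $w\circ\chi$ is holomorphic for some homeomorphism $w$ of $W_0$ into $W$ that fixes $S$ and is $\e$-close to the identity. Moreover, $w$ is holomorphic off the closure of $\chi(\{\bar\partial\chi\ne0\})$.
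\end{lemma}

\begin{proof}
We use the method of Ahlfors and Bers \cite{AB}. Take a holomorphic immersion $z\colon W\to\C$ \cite{GN} and a smoothly bounded $W_1$ with $W_0\Subset W_1\Subset W$. Let $\mu$ be the Beltrami coefficient of $\chi^{-1}$, extended by zero. The Cauchy--Green operator, adjusted by holomorphic interpolation, gives a bounded right inverse $T\colon L^4(W_1)\to H^{1,4}(W_1)$ of $\partial_{\bar z}$ with $Th|_S=0$.

For small $\delta$ a Neumann series solves $h=\mu(1+\partial_zTh)$. Then $Z=z+Th$ satisfies $\partial_{\bar z}Z=\mu\,\partial_zZ$ and $\sup|Z-z|=O(\delta)$. Define $w$, close to the identity, by $z\circ w=Z$. It is quasiregular, so its local degrees are positive. Two points with the same image lie near the centre of a coordinate disc of fixed size, and the winding number of $w$ on the boundary of that disc is one. Hence $w$ is injective. The other assertions follow from the choice of $\mu$.
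\end{proof}

We call $w\circ\chi$ a \emph{correction} of $\chi$.

\begin{lemma}\label{stable}
Let $g$ be a meromorphic embedding of a possibly disconnected surface $W$, with finitely many poles. There is an integer $k$ such that, for open sets $W_0\Subset W_1\subset W$, the map $g+h$ is a meromorphic embedding of $W_0$ whenever $h\colon W_1\to\C^2$ is holomorphic, small enough, and vanishes to order $k$ at the poles.
\end{lemma}

\begin{proof}
Blow up $\PP^2$ over the line at infinity until the branches of $g$ at its poles are smooth and disjoint. Then $g$ lifts to an injective immersion of $W$. Near a pole, the coordinates of the lift are rational functions of the components of $g$. So for large $k$ and small $h$, the lift of $g+h$ is holomorphic and uniformly close to that of $g$ near $\ol W_0$. It is therefore an injective immersion on $W_0$.
\end{proof}

\begin{lemma}\label{discs}
Let $g\colon R\to\PP^2$ be the normalization of the closure of an irreducible algebraic curve $V\subset\C^2$. Let $L\subset\C^2$ be compact and polynomially convex, and let $C\subset R$ be compact and free of poles. Assume that every component of $R\setminus(C\cup g^{-1}(L))$ contains a pole. Let $D$ be a finite union of disjoint closed discs, a neighbourhood of which is embedded by $g$ in $\C^2\setminus(L\cup g(C))$. Then for every compact $L'\subset\C^2$ there are automorphisms $\theta$, arbitrarily close to the identity on $L\cup g(C)$, with $\theta(g(D))\cap L'=\varnothing$.
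\end{lemma}

\begin{proof}
Enlarge the discs slightly so that they are coordinate discs, and let $D_t$, $0<t\le1$, be their radial contractions. Put $\Lambda_t=L\cup g(C\cup D_t)$. Removing disjoint closed discs and finitely many points does not disconnect a connected open set. Hence every component of $R\setminus g^{-1}(\Lambda_t)$ contains a pole. By Runge's theorem, with interpolation to high order over the singular points of $V$, the set $\Lambda_t\cap V$ is $\cO(V)$-convex. By (A3), $\Lambda_t$ is polynomially convex, and in the same way so is $L\cup g(C)$.

Use (A2) to move the images of the centres out of $L'$. Precompose with an automorphism that moves $g(D)$ very close to those images and is almost the identity on $L\cup g(C)$. It is given by (A1), applied to the radial contraction extended to tubular neighbourhoods of the discs.
\end{proof}

\begin{definition}
A map $f$ on $M$ is \emph{admissible} if $f=\Phi\circ g$, where $\Phi\in\Aut(\C^2)$ and $g$ is a meromorphic embedding of a neighbourhood of $M$ without poles on $bM$. The poles of $g$ in $M$ are called the poles of $f$, and we put $|f|=\infty$ there. Thus $|f|\colon M\to[0,\infty]$ is continuous.
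\end{definition}

The next lemma will be applied once in each of the two rounds.

\begin{lemma}\label{push}
Let $f$ be admissible on $M$, with pole set $P$. Let $C\subset M\setminus P$ be a compact, smoothly bounded, possibly disconnected subsurface, and let $F\subset M\setminus C$ be compact. Assume:
\begin{itemize}
\item[(i)] $|f|>r$ on $bM\cup\ol{M\setminus C}$.
\item[(ii)] Each circle either has a collar in $C$ or is a component of $F$. The other components of $F$ are cellular, and each pole is one of them.
\item[(iii)] Each component of $M\setminus C$ contains a pole or a circle.
\item[(iv)] One of the following holds:
\begin{itemize}
\item[(a)] $F$ is countable near each pole, and each circle $\Gamma_j\subset F$ has a point $p_j$ near which $F\setminus\Gamma_j$ is countable.
\item[(b)] $F$ contains no circle and is countable near each pole, except for one simple pole.
\end{itemize}
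\end{itemize}
Then for all $\e,r'>0$ there is an admissible $f'$ with pole set $P$ that satisfies {\rm(i)} and
\[
|f'-f|<\e\ \text{ on }C,\qquad |f'|>r'\ \text{ on }F.
\]
In case {\rm(a)}, if $e\in M\setminus bM$ is close enough to $p_1$, we may instead arrange that the pole set is $P\cup\{e\}$ and that $e$ is simple.
\end{lemma}

\begin{proof}
Write $f=\Phi\circ g$, and shrink $W$ so that $g$ is a meromorphic embedding of $W$ with pole set $P$. Choose $r_1>r$ for which (i) still holds, and put $L=\Phi^{-1}(\ol B_{r_1})$ and $L'=\Phi^{-1}(\ol B_{r'})$. Then
\begin{equation}\label{avoid}
g^{-1}(L)\cap\big(bM\cup\ol{M\setminus C}\big)=\varnothing.
\end{equation}
The changes in Steps 1 and 2 will be arbitrarily small on $C$ and will preserve \eqref{avoid}. Choose linear coordinates $(x,y)$ such that $x\circ g$ has a pole of the same order as $g$ at each point of $P$.

\smallskip\noindent\emph{Step 1: cusps.}
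For each circle $\Gamma_j\subset F$ take a coordinate $u$ centred at $p_j$ in which $M=\{\Re u\ge0\}$. For $\eta>0$ put
\[
\psi_\eta(u)=\frac{\eta}{\log(1+\eta/u)}=\int_0^1u^t(u+\eta)^{1-t}\,dt.
\]
The integral shows that $\Re\psi_\eta\ge0$ and $\Re\psi_\eta'>0$ for $\Re u\ge0$, $u\neq0$. Also $\psi_\eta(u)-u=O(\eta)$ uniformly.

Let $\chi=u+\beta\cdot(\psi_\eta-u)$ in these charts, where $\beta$ is a cutoff function equal to $1$ near $0$, and let $\chi$ be the identity elsewhere. For small $\eta$ the differential of $\chi$ has positive definite symmetric part in each chart. So $\chi$ is injective, and it has small dilatation. Let $\iota=w\circ\chi$ be a correction, with $w$ fixing $P$ and the $p_j$. Since $w$ is holomorphic near $p_j$, there is a holomorphic coordinate $\zeta_j$ centred at $p_j$ with
\begin{equation}\label{cusp}
1/\zeta_j(\iota(u))=\log(1+\eta/u).
\end{equation}
The right side lies in the half-strip $\Re\ge0$, $|\operatorname{Im}|\le\pi/2$. Until Step 5 we identify $M$ with $\iota(M)\subset W$.

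\smallskip\noindent\emph{Step 2: new poles.}
From each circle in $C$ run a short arc into $W\setminus M$ that misses $g^{-1}(L)$. Add its free endpoint to the list of points $p_j$, and choose a coordinate $\zeta_j$ there in which the arc is a segment of the positive axis. Let $M^+$ be the union of $M$ and these arcs.

Choose a meromorphic function $h_j$ on $W$ whose only pole is $p_j$, with $h_j=1/\zeta_j+O(1)$, and which vanishes on $P$ to the order $k$ of Lemma \ref{stable}. By \eqref{cusp}, the finite values of $h_j$ on $M^+$ lie within a bounded distance of $[0,\infty)$.

Choose vectors $v_j$ such that the numbers $x(v_j)\ne0$ have distinct arguments, and the points $[v_j]$ on the line at infinity are distinct and not in $g(P)$. Since $\C^2\setminus L$ is connected, general position gives disjoint smoothly embedded rays $\gamma_j\colon[0,\infty)\to\C^2\setminus L$ with the following properties. The ray starts at $g(p_j)$, transversally to $g(W)$, does not meet $g(M^+)$ again, and equals $tv_j$ for large $t$. After $\mathcal C^1$ approximation in the variable $1/(1+t)$, we may replace the last property by
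\[
\gamma_j(t)=tv_j+Q_j\big(1/(1+t)\big),\qquad Q_j\text{ a polynomial map}.
\]
Put $\gamma_j(\infty)=[v_j]$ and
\[
g_\delta=g+\sum_j\big(\gamma_j(\delta h_j)-\gamma_j(0)\big),\qquad\delta>0.
\]
As $\delta\to0$, the sum tends to $0$ away from the $p_j$, and it vanishes to order $k$ on $P$. If also $a\to p_j$ in $M^+$, then along a subsequence $\delta h_j(a)\to t\in[0,\infty]$ and $g_\delta(a)\to\gamma_j(t)$ in $\PP^2$. So for small $\delta$ the map $g_\delta$ satisfies \eqref{avoid} and avoids $L$ on the arcs.

We claim that $g_\delta$ is an injective immersion on $M^+$ off the poles when $\delta$ is small. Otherwise there is a sequence $\delta\to0$ with pairs $a,a'$ of points having the same image, where $a=a'$ stands for a critical point. By Lemma \ref{stable} and the description of the limits, we may assume that $a$ and $a'$ tend to the same $p_j$, with the same limit $t$.

In the coordinate $z=1/h_j$ we have $g_\delta=G_\delta(z)+\gamma_j(\delta/z)$, where $G_\delta\to g-\gamma_j(0)$ near $0$. In terms of divided differences,
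\[
G_\delta[z,z']=\frac{\delta}{zz'}\,\gamma_j[\delta/z,\delta/z'].
\]
The two brackets tend to the nonzero vectors $g'(0)$ and $\gamma_j'(t)$, where $\gamma_j'(\infty)=v_j$. So $\delta/(zz')$ is bounded, which forces $(\delta/z)(\delta/z')\to0$ and hence $t=0$. But then $g'(0)$ and $\gamma_j'(0)$ are proportional, contrary to transversality. This proves the claim.

As a map to $\PP^2$, $g_\delta$ is immersive at $p_j$ and takes the value $[v_j]$ nowhere else on $M^+$. Near $P$, Lemma \ref{stable} applies. Hence $g_\delta$ is a meromorphic embedding of a neighbourhood $W'$ of $M^+$, with poles $P\cup\{p_j\}$.

Shrink $W'$ and place it in a compact Riemann surface. By Runge's theorem and Lemma \ref{stable}, we may change $g_\delta$ on $W'$ by a small holomorphic map so that it becomes meromorphic on this surface. Passing to the normalization $R$ of the image curve, in which $W'$ is still embedded, we obtain a map as in Lemma \ref{discs}. We call it $g$ again.

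Every component $G$ of $R\setminus(C\cup g^{-1}(L))$ contains a pole. If $bG\subset g^{-1}(L)$, this follows from the maximum principle. Otherwise, by \eqref{avoid}, $G$ contains the outer side of a whole boundary curve of $C$. It then contains a component of $M\setminus C$ or one of the added arcs, and hence a pole by (iii).

\smallskip\noindent\emph{Step 3: the bounded part of $F$.}
We write $x$ also for $x\circ g$. Take $\rho$ so large that $|x|<\rho$ on $L\cup g(C)$ and that $M\cap\{|x|\ge\rho\}$ lies in small neighbourhoods of the poles. Then $F\cap\{\rho\le|x|<\infty\}$ is the union of a countable set and a relatively closed set $F_*$ on which $x$ is injective. The set $F_*$ is as follows.

In case (a), $F_*$ consists of the sides of the cusps. Near $p_j$ we have $x=\delta x(v_j)/\zeta_j+O(1)$. By \eqref{cusp}, for large $\rho$ the cusps are mapped injectively onto disjoint strips. So $x(F_*)$ is a finite union of disjoint rays, along each of which $|x|$ increases strictly from $\rho$ to $\infty$. Put $\rho_1=\rho$.

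In case (b), $F_*$ is the part of $F$ near the exceptional pole, and there are no rays. That pole is a component of $F$. So we can choose $\rho_1>\rho$ such that no continuum in $F_*$ meets both $\{|x|=\rho\}$ and $\{|x|=\rho_1\}$.

The set $F'=F\cap\{|x|\le\rho_1+1\}$ is compact and contains no pole. Each of its components lies in a proper arc of a circle or in a cellular component of $F$ other than a pole. By (T2), $F'$ is covered by disjoint closed discs in $W'$ that miss $C$, $g^{-1}(L)$ and the poles. Lemma \ref{discs} gives an automorphism $\theta$, close to the identity on $L\cup g(C)$, such that $g(F')$ misses the polynomially convex set $Q=\theta^{-1}(L')$.

\smallskip\noindent\emph{Step 4: the shear.}
Choose $\rho'>\rho_1+1$ with $Q\subset\{|x|<\rho'\}$. Call a function $s$ \emph{good over} a set $Y\subset\C$ if $(x,y+s(x))\notin Q$ for all $(x,y)\in g(F)$ with $x\in Y$. The zero function is good over $\ol\Delta_{\rho_1+1}$, and a large constant $c$ is good over $\C$.

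Let $T$ be the union of $\ol\Delta_{\rho_1}$ and the parts of the rays in $\ol\Delta_{\rho'}$. Each ray has a subarc in $\{\rho_1<|x|<\rho_1+1\}$ over which $F$ contains only the side of the cusp, because the points of $F$ near $P$ project to a closed countable set. Let $(x_0,y_0)\in g(F)$ lie over the middle of this subarc. The slice of $Q$ over $x_0$ has connected complement. So there is a path $\sigma$ from $0$ to $c$ with $(x_0,y_0+\sigma)\notin Q$.

Define a continuous function on $T$ that is $0$ on the disc and on each ray until just before $x_0$, runs through $\sigma$ on a very short arc, and equals $c$ afterwards. It is good over $T$. By Mergelyan's theorem we can approximate it by a polynomial $s_1$, which is then good over a simply connected neighbourhood $O$ of $T$.

Consider the compact set $Z=\ol\Delta_\rho\cup x(F\cap\{|x|\le\rho'\})$. By Step 3, its component $Z_0$ containing $\ol\Delta_\rho$ lies in $T$. No other component separates $Z_0$ from infinity. In case (a) the other components are points. In case (b) a separating one would come from a cellular component of $F$ enclosing the exceptional pole, which is impossible.

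By (T1) there is a closed Jordan domain $Z_1\subset O$ that contains $Z_0$ and whose boundary misses $Z$. The polynomial hull of $Z\setminus Z_1$ is disjoint from $Z_1$. Runge's theorem gives a polynomial $s$ close to $s_1$ on $Z_1$ and close to $c$ on $Z\setminus Z_1$. It is good over $\C$ and small on $\ol\Delta_\rho$.

Put $\Psi(x,y)=\theta(x,y+s(x))$. This automorphism is close to the identity on $L\cup g(C)$, and $\Psi(g(F))$ misses $L'$. If it is close enough, then $\Psi(L)\supset\Phi^{-1}(\ol B_r)$. So $\Phi\circ\Psi\circ g$ satisfies all the required inequalities.

\smallskip\noindent\emph{Step 5: removing the new poles.}
Return to the original $M$ and let $\chi'$ be an inward shift. The map $\iota\circ\chi'$ is defined near $M$, has small dilatation, and omits the $p_j$. Correct it in $W'$, keeping $P$ and the $p_j$ fixed, to a holomorphic injection $\iota'$. This is uniformly close to $\iota$ on $M$ and still omits the $p_j$. Then $f'=\Phi\circ\Psi\circ g\circ\iota'$ is admissible with pole set $P$, and the strict inequalities persist by compactness.

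If $e$ is close to $p_1$, then so is $\iota(\chi'(e))$. Before correcting, compose with a diffeomorphism that is supported near $p_1$, is $\mathcal C^1$-close to the identity, and takes this point to $p_1$. Then $f'$ has an additional simple pole at $e$.
\end{proof}

\begin{definition}
Let $X$ satisfy $(*)$. A \emph{model} of $X$ is a pair $(M,f)$, where $X$ is realized as a domain in the interior of $M$ and $f$ is an admissible map on $M$ whose poles are exactly the punctures of $X$. A \emph{hole} is a component of $M\setminus X$ that misses $bM$. The model is \emph{trimmed} if every circle is a component of $M\setminus X$ and every hole is cellular.
\end{definition}

In the next four lemmas we fix a compact, connected, smoothly bounded set $K\subset X$. We require that no component of $X\setminus K$ is relatively compact in $X$, and that those containing a puncture are punctured discs. An \emph{$r$-model} is a model with $|f|>r$ on $\ol{M\setminus K}$. To \emph{modify} it is to pass to another $r$-model whose map is as close as we wish to $f$ on $K$. The components of $M\setminus K$ are called \emph{chambers}. In a trimmed model they correspond bijectively to the components of $X\setminus K$.

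\begin{lemma}\label{trim}
Every $r$-model can be modified to a trimmed one. In doing so we may cut out any given nondegenerate hole, replacing it by circles.
\end{lemma}

\begin{proof}
Delete from $M$ the components of $M\setminus X$ that meet $bM$, and the given hole. If a remaining hole $E$ is not cellular, delete it too. This lowers the genus: $E$ has a basis of connected, smoothly bounded neighbourhoods with connected complement, and the small ones are not discs. So after finitely many deletions all holes are cellular.

What remains has finite topological type and no punctures. It is therefore the interior of a compact bordered surface $M_1$. Regard an inward shift of $M_1$ as a map into $W$ and correct it, fixing the punctures of $X$. The resulting injection $\iota$ is holomorphic near $M_1$, is close to the identity on $K$, and maps $\ol{M_1\setminus K}$ into a small neighbourhood of $\ol{M\setminus K}$. Then $(M_1,f\circ\iota)$ is the required model.
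\end{proof}

The following lemma is where the non-weak ends in $(*)$ are used.

\begin{lemma}\label{open}
Let $X\subset M$ satisfy $(*)$, let $\{e\}$ be a hole that is not a puncture, and let $D$ be a small coordinate disc about $e$. There is a holomorphic injection $\iota\colon X\to W$ with $e\notin\ol{\iota(X)}$. Off $D$ it is the restriction of a homeomorphism $w$ defined near $M$, which fixes $e$ and the punctures and is holomorphic off $\ol D$. Moreover $\iota(X\cap D)\subset w(D)$, and $w$ is as close to the identity as we wish.
\end{lemma}

\begin{proof}
Write $D=\{|\zeta|<1\}$. By (T1) there is a Jordan curve $c\subset X\cap\{|\zeta|<\eta\}$ around $e$. Let $\Omega$ be the domain in the $\zeta$-sphere consisting of $c$, its exterior, and the part of $X$ inside $c$.

By $(*)$, some end of $X$ inside $c$ has a nondegenerate cluster set in some realization of $X$ in a compact surface. There the complement of the corresponding continuum is the interior of a bordered surface, and our end is one of its circles. Take a thin collar of this circle, bounded by a curve in $X$. Attach it to $\Omega$ along their common part in $X$, and cap the circle with a disc. The result has genus zero and so embeds in the sphere. Hence there is a univalent map $\varphi(\zeta)=\zeta+O(1)$ on $\Omega$ that omits a neighbourhood of $0$.

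Since $\varphi$ is univalent and zero-free on $\{|\zeta|>\eta\}$, it tends to the identity uniformly on $\{|\zeta|\ge1/3\}$ as $\eta\to0$. Let $\beta$ be a cutoff function in $D$ equal to $1$ for $|\zeta|\le1/2$. For small $\eta$, the map $\chi=\zeta+\beta\cdot(\varphi-\zeta)$, extended by the identity, is injective on $X$, has small dilatation, and omits a neighbourhood of $e$. Let $\iota$ be its correction.
\end{proof}

\begin{lemma}\label{gate}
Every $r$-model can be modified to a trimmed one in which each chamber without a puncture contains a circle $\Gamma$ and a point $p\in\Gamma$ with one of these properties:
\begin{itemize}
\item[(G1)] $M\setminus X$ coincides with $\Gamma$ near $p$.
\item[(G2)] $p$ is a limit of holes that are points.
\end{itemize}
\end{lemma}

\begin{proof}
Trim the model and treat the chambers one at a time. The modifications in one chamber do not affect the topology of $X\subset M$ in the others. If the chamber contains no circle, cut out a nondegenerate hole by Lemma \ref{trim}, first creating one by Lemma \ref{open} if necessary. So we may assume that it contains a circle $\Gamma$, with a collar $\{\kappa<|\zeta|\le1\}$.

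By (T1) there is a Jordan curve $c\subset X\cap\{1-\eta<|\zeta|<1\}$ parallel to $\Gamma$. Let $\Omega\subset\Delta_1$ be the union of the inside of $c$ in the $\zeta$-plane with the part of $X$ in the collar. Among the univalent maps $\varphi\colon\Omega\to\Delta_1$ with $\varphi(0)=0$, choose one maximizing $\varphi'(0)>0$. This is the circular slit disc map (see \cite{RW}): the components of $\ol\Delta_1\setminus\varphi(\Omega)$ are the unit circle, arcs of concentric circles, and points. Indeed, otherwise composition with the canonical map of a simply or doubly connected domain would increase $\varphi'(0)$.

Since $\varphi'(0)\ge1$ and $\Omega\supset\Delta_{1-\eta}$, the Schwarz lemma shows that $\varphi$ tends to the identity locally uniformly as $\eta\to0$. Join $\varphi$ to the identity by a cutoff function on a fixed annulus in the collar, and correct the resulting map $X\to M$. We obtain a trimmed $r$-model $(w(M),f)$. In a holomorphic coordinate near $\Gamma$, all its holes are concentric arcs or points.

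If point holes accumulate on $\Gamma$, we have (G2). If no holes accumulate on $\Gamma$, we have (G1). Otherwise there is a nonempty compact, relatively open set $E'\subset M\setminus X$ near $\Gamma$ whose components are all concentric arcs. Their quotient space is compact and totally disconnected. For a closed interval $I$ of angles with rational endpoints, the arcs that span $I$ form a closed subset of it, and these countably many subsets cover it.

By Baire's theorem there is a nonempty compact open set $E''\subset E'$ all of whose arcs span the same $I$. Take an arc of largest radius in $E''$. Its outer side over $I$ is free of other holes, because $E''$ has positive distance from the rest of $M\setminus X$. Cutting out this arc gives a circle with property (G1).
\end{proof}

\begin{lemma}\label{step}
Let $(M,f)$ be a model with $|f|>r$ on $\ol{X\setminus K}$, and let $A\subset X\setminus bK$ be closed and discrete in $X$. For all $\e,r'>0$ there is a model $(M',f')$ with
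\[
|f'-f|<\e\text{ on }K,\quad |f'|>r\text{ on }X\setminus K,\quad |f'|>r'\text{ on }bX\cup(A\setminus K).
\]
\end{lemma}

\begin{proof}
Shrink $M$ to a neighbourhood of $\ol X$ to get an $r$-model, and apply Lemma \ref{gate}. There is at least one chamber without a puncture, and we treat these chambers in turn. Let $U$ be one of them, with its distinguished point $p\in\Gamma$. Let $C_0$ be the complement in $M$ of $U$ and of the chambers containing punctures.

\smallskip\noindent\emph{First round.}
Apply Lemma \ref{push}(a) with $C=C_0$ and $p_1=p$, taking for $F$ the union of the circles in $U$ and the punctures. We obtain $|f|>r'$ on these circles. In case (G2) we use the last assertion of the lemma to give $f$ an additional simple pole at a point hole $e\in U$.

\smallskip\noindent\emph{Second round.}
By (T1), choose disjoint thin closed collars of the circles in $U$, bounded by curves in $X\setminus A$, on which $|f|>r'$. In case (G1) omit the collar of $\Gamma$. In case (G2) take the collars so thin that they miss $e$. Let $N$ be their union and put
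\[
C=C_0\cup N,\qquad F=\big((M\setminus X)\cup A\big)\setminus C.
\]
The set $F$ is compact, and conditions (i) and (ii) of Lemma \ref{push} hold. The components of $M\setminus C$ are the chambers with punctures and the connected set $U\setminus N$, which contains $\Gamma$ or $e$. This gives (iii). Finally, (G1) gives (iv)(a) and (G2) gives (iv)(b).

Apply the lemma. Now $|f|>r'$ on $(M\setminus X)\cup A$ within $U$ and within the chambers with punctures. Indeed, this holds on $F$ by the lemma and on $N$ by approximation.

In case (G2) we must remove the pole at $e$. Apply Lemma \ref{open} with $D$ very small, and replace $M$ by $w(M)$ minus a small disc about $e$ that misses $\ol{\iota(X)}$. Since $\iota$ is uniformly close to the inclusion and $|f|$ is continuous, the inequalities on $bX\cup A$ persist. We again have an $r$-model, and the untreated chambers retain their properties.

When a later chamber is treated, $U$ lies in $C_0$, so the inequality obtained in $U$ is preserved by approximation. After the last chamber we have the required model.
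\end{proof}

\begin{theorem}\label{general}
If $X$ satisfies $(*)$ and has a model, then $X$ embeds with interpolation.
\end{theorem}

\begin{proof}
Let $A=\{a_j\}$. By (A4) it suffices to find a proper embedding whose first component tends to infinity along $A$. We construct models $(M_n,f_n)$, numbers $r_n\ge n$ and an exhaustion $K_n$ of $X$ such that
\[
|f_n|<r_n\text{ on }K_{n-1},\qquad |f_n|>r_n\text{ on }bX\cup(A\setminus K_{n-1}).
\]
After an affine change of coordinates, the given model satisfies $|f_1|>1$ everywhere. Take $r_1=1$ and $K_0=\varnothing$.

Given $f_n$, choose $r_n^*>r_n$ for which the second inequality still holds. The set $\{a\in X:|f_n(a)|\le r_n^*\}$ is compact. Choose $K_n$ as in Lemma \ref{step}, with $bK_n\cap A=\varnothing$, so that its interior contains this set and the $n$th member of a fixed exhaustion. By (A2) there is an automorphism $\theta_n$, close to the identity on $\ol B_{r_n^*}$, that sends the finite set $f_n(A\cap K_n\setminus K_{n-1})$ into $\{|z_1|>n\}$. Choose $r_{n+1}>n+1+\max_{K_n}|\theta_n\circ f_n|$. Lemma \ref{step}, applied to $\theta_n\circ f_n$ with $K=K_n$, $r=r_n$ and $r'=r_{n+1}$, gives $f_{n+1}$.

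Thus $f_{n+1}$ is as close as we wish to $\theta_n\circ f_n$ on $K_n$, and to $f_n$ on $K_{n-1}$. Also $|f_{n+1}|>r_n$ off $K_n$, and $\theta_{n+1}$ almost preserves this inequality. If the errors decrease fast enough, the $f_n$ converge to an embedding $f$ of $X$ with $|f|>r_n-1$ on $K_{n+1}\setminus K_n$. Its first component has modulus greater than $n-1$ on $A\cap K_n\setminus K_{n-1}$. So $f$ is proper and $f(A)$ is tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
If all ends of $X$ are punctures, let $R$ be the compact surface obtained by filling them in. Otherwise $X$ has a non-weak end. Take a realization in which that end is nondegenerate, delete its complementary component and the non-cellular ones as in Lemma \ref{trim}, and cap the resulting circles with discs. We obtain a compact surface $R$, of the same genus as $X$, in which $X$ is not dense.

Let $P\subset R$ be the set of punctures. Choose a point $o$ in $P$ in the first situation, and outside $\ol X$ in the second. For (1) and (2) we give a meromorphic map $g$ on $R$ with pole set $P\cup\{o\}$ that is an embedding elsewhere. In the first situation its image is an algebraic curve, and (A4) applies. In the second it provides a model, and Theorem \ref{general} applies.

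For (1), take $o=\infty$ and $g=\big(z,\sum_{p\in P\setminus\{o\}}(z-p)^{-1}\big)$.

For (2) we use the construction of \cite{Sat,KP}. Make $o$ the origin of the torus and let $\wp$ be the Weierstrass function. Let $P'$ consist of those $p\in P\setminus\{o\}$ with $-p\notin P$, and put $P''=P\setminus(P'\cup\{o\})$. Let $l$ be a polynomial with simple zeros exactly on $\wp(P')$, and $k$ a polynomial with $k(\wp(p))=\wp'(p)$ for $p\in P'$. Set
\[
g=\Big(\wp,\ \frac{\wp'+k(\wp)}{l(\wp)}+\sum_{t\in\wp(P'')}\frac1{\wp-t}\Big).
\]
Off the fibres over $\wp(P)$, this differs from $(\wp,\wp')$ by a fibrewise affine map. The fibres over $\wp(P'')$ consist of poles. For $p\in P'$ the map has a pole at $p$ and is holomorphic at $-p$, where $d\wp\ne0$. So $g$ is as required.

In case (3) the given immersion, restricted to a smoothly bounded neighbourhood of $\ol X$, is a model.

For the last assertion, choose generators $x,v$ of the function field of $R$. Let $T\subset\C$ consist of the finite values of $x$ on $P$, at the poles of $v$, and at the finitely many points where $(x,v)$ fails to be an injective immersion. For large $N$, the map $g=\big(x,v+\sum_{t\in T}(x-t)^{-N}\big)$ is a meromorphic embedding of $R$ with pole set $x^{-1}(T\cup\{\infty\})\supset P$. In the first situation we conclude by (A4).

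In the second, $bX$ is nowhere dense. By Lemma \ref{correct} we can move $X$ slightly by a holomorphic injection, fixing $P$, so that no other pole lies on $bX$. If $S$ is the set of poles in $X$, then $X\setminus S$ satisfies $(*)$ and has a model.
\end{proof}

\section{Proof of Theorem \ref{All}}

Put $A=\{a_j\}$. We construct a holomorphic function $x$ tending to infinity along $A$, and a meromorphic function $y$ whose pole set $P$ misses $A$, such that $(x,y)$ embeds $X\setminus P$ properly. The theorem then follows from (A4). As in \cite{Bis,EG,Sch}, the function $x$ is almost proper. The difference is that poles take the place of further coordinates in separating its sheets.

\smallskip\noindent\emph{The function $x$.}
Exhaust $X$ by connected Runge compact sets $C_n$ with analytic boundaries that miss $A$, and put $C_0=\varnothing$. We arrange that
\[
|x|>n\quad\text{on }bC_n\cup(A\cap C_n\setminus C_{n-1}).
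\]
At stage $n$, first use Runge's theorem to make the current function large at the finitely many new points of $A$, changing it little on $C_{n-1}$. Then add $kh^N$ with $N$ large. Here $k\in\cO(X)$ vanishes on $A\cap C_n$ and nowhere on $bC_n$. The function $h\in\cO(X)$ satisfies $|h|<1$ on $C_{n-1}$ and $|h|>1$ on $bC_n$; it is obtained by approximating a multiple of an Ahlfors function of $C_n$. Let $x$ be the limit. In particular $x(A)$ is closed and discrete.

Put
\[
K_n=C_n\cap\{|x|\le n\},\qquad N_n=(C_{n+1}\setminus C_n)\cap\{|x|\le n\}.
\]
The $K_n$ exhaust $X$. The compact sets $K_n$ and $N_n$ are disjoint, and their union is Runge. Each of them, if nonempty, has a neighbourhood that $x$ maps as a finite branched covering onto a neighbourhood of $\ol\Delta_n$.

Let $v$ be meromorphic near one of these sets, without poles over $x(A)$. Call a value $t$ \emph{bad} if $(x,v)$ fails to be injective and immersive at the points over $t$ that are not poles. By adding a small holomorphic function, vanishing to any given order at the poles, we can adjust the $1$-jets of $v$ on finitely many fibres. So we can arrange that no point of $x(A)\cap\ol\Delta_n$ is bad, and that $v$ separates some unramified fibre. The discriminant of $v$ is then not identically zero, so there are only finitely many bad values near $\ol\Delta_n$. We say that $v$ is in \emph{general position}.

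\smallskip\noindent\emph{The function $y$.}
We construct meromorphic functions $y_n$, without poles over $x(A)$, such that $(x,y_n)$ is a meromorphic embedding near $K_n$. To start, take a holomorphic function in general position on $K_1$ and add $\sum(x-t)^{-1}$, summed over its bad values.

Suppose that $y_n$ is given. Choose a polynomial $l$, vanishing only at the values of $x$ at the poles of $y_n$ in $K_n$, such that $l(x)y_n$ is holomorphic near $K_n$. Choose $v\in\cO(X)$ in general position and without zeros on $N_n$. Let $m$ be a polynomial whose zeros are the bad values of $v$. Define
\[
y^*=y_n\ \text{ near }K_n,\qquad y^*=\frac{c\,v}{l(x)\,m(x)}\ \text{ near }N_n.
\]
The map $(x,y^*)$ is a meromorphic embedding near $N_n$, since all points over bad values have become poles. For a large constant $c$ we have $|y^*|>n$ on $N_n$. We also have that $|l(x)y^*|$ is everywhere larger near $N_n$ than its supremum near $K_n$. Hence $(x,y^*)$ is a meromorphic embedding near $K_n\cup N_n$.

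By Runge's theorem there is a meromorphic function $\tilde y$ on $X$, with no poles outside $K_n\cup N_n$, such that $\tilde y-y^*$ is holomorphic and small near this set and vanishes to high order at the poles. We may take $\tilde y$ in general position on $K_{n+1}$. By Lemma \ref{stable}, its bad values in $\ol\Delta_{n+1}$ lie outside $\ol\Delta_n$. Let $\tilde m$ be a polynomial whose zeros are these values. Let $q$ be a polynomial that vanishes to high order at the values of $x$ at the poles of $\tilde y$, and nowhere else. For small $\eta\neq0$ put
\[
y_{n+1}=\tilde y+\eta\,q(x)/\tilde m(x).
\]
Adding a function of $x$ creates no new double or critical points, and every point over a bad value is now a pole. So $(x,y_{n+1})$ is a meromorphic embedding near $K_{n+1}$. Moreover $|y_{n+1}|>n$ on $N_n$. The difference $y_{n+1}-y_n$ is holomorphic on $K_n$, is as small as we wish there, and vanishes to any prescribed order at the poles.

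By Lemma \ref{stable}, the choices can be made so that $y_n$ converges to a meromorphic function $y$ for which $(x,y)$ is a meromorphic embedding of $X$, and $|y|>n-1$ on $N_n$. The poles of $y$ in $K_n$ are those of $y_n$. They therefore form a closed discrete set $P$ that misses $A$. At each point of $K_{n+1}\setminus K_n$, either $|x|>n$ or the point lies in $N_n$. Hence $(x,y)$ is proper on $X\setminus P$.\qed

\begin{thebibliography}{99}
\bibitem{AB} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960).
\bibitem{AF} A. Alarc\'on and F. Forstneri\v c, \emph{Embedded complex curves in the affine plane}, Ann. Mat. Pura Appl. (2024), arXiv:2301.10304.
\bibitem{AL} A. Alarc\'on and F. J. L\'opez, \emph{Proper holomorphic embeddings of Riemann surfaces with arbitrary topology into $\C^2$}, J. Geom. Anal. 23 (2013).
\bibitem{Bis} E. Bishop, \emph{Mappings of partially analytic spaces}, Amer. J. Math. 83 (1961).
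\bibitem{DW} G. D. Di Salvo and E. F. Wold, \emph{Proper holomorphic embeddings of complements of large Cantor sets in $\C^2$}, arXiv:2112.07514.
\bibitem{EG} Y. Eliashberg and M. Gromov, \emph{Embeddings of Stein manifolds of dimension $n$ into the affine space of dimension $3n/2+1$}, Ann. of Math. 136 (1992).
\bibitem{F99} F. Forstneri\v c, \emph{Interpolation by holomorphic automorphisms and embeddings in $\C^n$}, J. Geom. Anal. 9 (1999).
\bibitem{Fbook} F. Forstneri\v c, \emph{Stein Manifolds and Holomorphic Mappings}, 2nd ed., Springer, 2017.
\bibitem{FIKP} F. Forstneri\v c, B. Ivarsson, F. Kutzschebauch and J. Prezelj, \emph{An interpolation theorem for proper holomorphic embeddings}, Math. Ann. 338 (2007).
\bibitem{FW09} F. Forstneri\v c and E. F. Wold, \emph{Bordered Riemann surfaces in $\C^2$}, J. Math. Pures Appl. 91 (2009).
\bibitem{FW13} F. Forstneri\v c and E. F. Wold, \emph{Embeddings of infinitely connected planar domains into $\C^2$}, Anal. PDE 6 (2013).
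\bibitem{GN} R. C. Gunning and R. Narasimhan, \emph{Immersion of open Riemann surfaces}, Math. Ann. 174 (1967).
\bibitem{HS} Z.-X. He and O. Schramm, \emph{Fixed points, Koebe uniformization and circle packings}, Ann. of Math. 137 (1993).
\bibitem{KLW} F. Kutzschebauch, E. L\o w and E. F. Wold, \emph{Embedding some Riemann surfaces into $\C^2$ with interpolation}, Math. Z. 262 (2009).
\bibitem{KP} F. Kutzschebauch and P.-M. Poloni, \emph{Embedding Riemann surfaces with isolated punctures into the complex plane}, arXiv:1811.08157.
\bibitem{Maj} I. Majcen, \emph{Embedding certain infinitely connected subsets of bordered Riemann surfaces properly into $\C^2$}, J. Geom. Anal. 19 (2009).
\bibitem{Oik} K. Oikawa, \emph{On the stability of boundary components}, Pacific J. Math. 10 (1960).
\bibitem{OAI} OpenAI, \emph{Koebe's circle-domain conjecture}, preprint, September 2026, github.com/openai/math.
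\bibitem{Or} S. Yu. Orevkov, \emph{A proper analytic embedding of $\C\PP^1$ minus a Cantor set into $\C^2$}, Russian Math. Surveys 63 (2008).
\bibitem{RW} E. Reich and S. E. Warschawski, \emph{On canonical conformal maps of regions of arbitrary connectivity}, Pacific J. Math. 10 (1960).
\bibitem{RR} J.-P. Rosay and W. Rudin, \emph{Holomorphic maps from $\C^n$ to $\C^n$}, Trans. Amer. Math. Soc. 310 (1988).
\bibitem{Sat} A. Sathaye, \emph{On planar curves}, Amer. J. Math. 99 (1977).
\bibitem{Sch} J. Sch\"urmann, \emph{Embeddings of Stein spaces into affine spaces of minimal dimension}, Math. Ann. 307 (1997).
\bibitem{W} E. F. Wold, \emph{Proper holomorphic embeddings of finitely and some infinitely connected subsets of $\C$ into $\C^2$}, Math. Z. 252 (2006).
\end{thebibliography}
\end{document}
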